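\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\title[Instanton numbers of isolated rational curves]{Instanton numbers of isolated rational curves in Calabi-Yau threefolds: positivity and contractibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\renewcommand{\P}{\mathbf{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\pf}{\textsc{Proof:} }

\begin{document}

\begin{abstract}
Let $C$ be an isolated curve with rational components in a Calabi-Yau threefold, with arbitrary singularities and normal bundles. We prove the following about its contribution to the genus 0 Gromov-Witten invariants.
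\begin{enumerate}
\item The contribution in a class $\gamma$ is $\sum_{n|\gamma}k_{\gamma/n}/n^{3}$, where the $k_\gamma$ are non-negative integers. They count the rational curves in a deformation of a neighborhood of $C$ in which all rational curves are disjoint $(-1,-1)$ curves.
\item If $C$ is connected, it is contractible if and only if all but finitely many $k_\gamma$ vanish. If $C$ is irreducible and not contractible, then every $k_d$ is positive. Thus an irreducible $C$ is contractible if and only if $k_7=0$.
\end{enumerate}
In particular, on a threefold with finitely many rational curves of each degree, every instanton number is at least the number of rational curves in its class.
\end{abstract}

\maketitle

\section{Motivation and Results}

String theory rewrites the genus 0 Gromov-Witten invariants $N_\beta$ of a Calabi-Yau threefold $Y$ in terms of \emph{instanton numbers} $n_\beta$:
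\begin{equation}\label{eq:inst}
N_\beta=\sum_{n|\beta}\frac{n_{\beta/n}}{n^3},\qquad \beta\in H_2(Y,\Z)/\text{torsion}.
\end{equation}
The model for this formula is a $(-1,-1)$ curve, that is, a smooth rational curve with normal bundle $\O(-1)\oplus\O(-1)$, whose covers of degree $n$ contribute $n^{-3}$ \cite{AM,Vo}. If the rational curves of $Y$ were disjoint $(-1,-1)$ curves, $n_\beta$ would count them. This already fails for the general quintic \cite{Va}. Bryan, Katz and Leung \cite{BKL} therefore asked what other rational curves contribute. They gave the answer for a sufficiently generic curve with one node and for a smooth contractible curve.

The $n_\beta$ are now known to be integers \cite{IP}. That proof counts pseudo-holomorphic curves with signs, so it gives no inequality between $n_\beta$ and the number of rational curves. Contractible curves are also well understood: see \cite{Ka} for the relation with sheaves, \cite{NW} for reducible curves, and \cite{BW} for a classification. These results start from the contraction, and an isolated curve need not have one \cite{Cl,Ji}. In this paper we treat all isolated rational curves, and we show that their instanton numbers decide whether a contraction exists.

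Throughout, $Y$ is a complex 3-fold and $C=C_1\cup\dots\cup C_m\subset Y$ is a compact reduced curve whose components are rational and satisfy $K_Y\cdot C_i=0$. A \emph{rational curve} is always irreducible, but may be singular. Degrees are measured by a K\"ahler form $\omega$ near $C$. When $C$ is irreducible we give it degree 1.

\begin{defn}
The curve $C$ is \emph{$d$-isolated} if it has a neighborhood in which every rational curve of degree at most $d$ is a component of $C$. It is \emph{isolated} if it is $d$-isolated for every $d$.
\end{defn}

No infinitesimal rigidity is required, and curves of higher genus may move. Clemens' conjecture predicts that every such curve on a very general quintic is isolated.

Suppose that $C$ is $d$-isolated and that $\gamma=\sum\gamma_i[C_i]$ is effective of degree at most $d$. The genus 0 stable maps to $C$ of class $\gamma$ form a compact open subset of the space of stable maps to $Y$. Let $N_\gamma$ be the degree of the virtual class on this subset, and define $k_\gamma=k_\gamma(C)$ by
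\[
N_\gamma=\sum_{n|\gamma}\frac{k_{\gamma/n}}{n^3}.
\]
For irreducible $C$ we write $k_j=k_{j[C]}$.

\begin{thm}\label{thm:count}
A small neighborhood of $C$ has arbitrarily small deformations in which all rational curves are pairwise disjoint $(-1,-1)$ curves. If $K_Y$ is trivial, these can be chosen with trivial canonical bundle. If $C$ is $d$-isolated and $\deg\gamma\le d$, then $k_\gamma$ is the number of these curves of class $\gamma$ near $C$. In particular, $k_\gamma$ is a non-negative integer.
\end{thm}

We call a connected curve \emph{contractible} if it is the exceptional set of a proper bimeromorphic morphism, defined on a neighborhood, which maps it to a point. A contractible irreducible $C$ is smooth, and $k_j>0$ exactly when $j$ is at most Koll\'ar's length, which is at most 6 \cite[Theorem 1.5]{BKL}. Our main results are converses to this statement.

\begin{thm}\label{thm:irr}
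Let $C$ be irreducible and $d$-isolated, with $d\ge6$. If $C$ is not contractible, then $k_j>0$ for all $1\le j\le d$. In particular, a $7$-isolated irreducible curve is contractible if and only if $k_7=0$.

If $C$ has at least two singular points, or is smooth with normal bundle $\O(a)\oplus\O(-a-2)$ and $a\ge3$, then $k_j\ge2^{j-1}$ for $1\le j\le d$.
\end{thm}

\begin{thm}\label{thm:red}
Let $C$ be connected and isolated. Then $C$ is contractible if and only if $k_\gamma=0$ for all but finitely many $\gamma$.
\end{thm}

\begin{cor}\label{cor:global}
Let $Y$ be a projective Calabi-Yau threefold with finitely many rational curves of each degree.
\begin{enumerate}
\item Each $n_\beta$ is at least the number of rational curves of class $\beta$.
\item Equality holds for all $\beta$ if and only if the rational curves of $Y$ are disjoint $(-1,-1)$ curves.
\item If $n_{j\beta}=0$ for some $j\ge1$, then every rational curve of class $\beta$ is smooth and contractible.
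\end{enumerate}
Part (1) needs finiteness only in degrees at most $\deg\beta$. So any projective Calabi-Yau threefold with a negative instanton number contains a uniruled surface.
\end{cor}

Earlier criteria for contractibility use sequences of ideal sheaves \cite{Re,Ji,Ze} or noncommutative deformations \cite{DW}. In physics, rays carrying only finitely many nonzero instanton numbers are used to locate flops \cite{GH}. Theorem \ref{thm:red} justifies a local form of that principle.

We prove Theorem \ref{thm:count} by cutting a neighborhood of $C$ along a thickened circle and gluing it back differently. The use of such regluings to obtain transversality is due to Pardon \cite{Pa}; we need a volume-preserving version that also separates curves. Most of the work is in Theorem \ref{thm:irr}. We thicken a smooth curve one step at a time, as in \cite{Ji}, and determine every way in which this process can fail to produce a contraction. Either we reach a thickening of genus one, which deforms to a cycle of rational curves, or we reach a thickening governed by a cone over an elliptic curve. In the second case, a deformation to a non-torsion point of that elliptic curve yields isolated genus 0 thickenings of every multiplicity. Theorem \ref{thm:red} then follows from a sequence of flops, which terminates because of positivity.

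Isolation is a hypothesis here, and we prove no new case of Clemens' conjecture. We also have no closed formula for $k_\gamma$ in general, since it depends on higher order neighborhoods of $C$.

Section \ref{sec:def} constructs the deformations and proves Theorem \ref{thm:count}. Section \ref{sec:irr} treats irreducible curves and Section \ref{sec:red} reducible ones. In Section \ref{sec:ex} we compute all the $k_j$ for a non-contractible smooth curve.

\section{The neighborhood of an isolated curve and its deformations}\label{sec:def}

A line bundle of positive degree on each $C_i$ has a metric of positive curvature near $C$. Indeed, choose a metric whose curvature is positive along $C$, and in all directions at the singular points. Then multiply it by $e^{-A\rho}$, where $A\gg0$ and $\rho$ is patched together from the squared moduli of local equations of $C$. In particular, $\omega$ exists.

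A \emph{tube} on $C_i$ is a coordinate polydisc $\{|z|\le4,\ |x|,|y|\le1\}$, centered at a smooth point of $C$ on $C_i$, which meets $C$ in $\{x=y=0\}$. If a holomorphic volume form is given, we choose the coordinates so that it is a constant multiple of $dz\wedge dx\wedge dy$. Fix disjoint tubes, one on each component. Let $U$ be a neighborhood that deformation retracts onto $C$ and meets each tube within $|x|,|y|<1/4$.

The divisors $D_i=\{z=0\}\subset U$ are dual to the basis $[C_i]$ of $H_2(U,\Z)$. In the $i$-th tube, a compact curve of class $\gamma$ is a $\gamma_i$-sheeted branched cover of the $z$-disc. Every compact curve has positive degree, so it passes through some tube.

Let $J_0$ be the given complex structure. The letter $J$ will denote a nearby complex structure on $U$ that agrees with $J_0$ on the tubes. The nearby fibers of any holomorphic deformation of $Y$ have this form, if we choose the tubes inside product charts of the deformation.

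\subsection{Regluing.}
Let $H(z,u,v)$ be a small holomorphic function on $\{1/2<|z|<4,\ |u|,|v|<1\}$. The rule
\[
\phi_H(z,u,v+H_u)=(z,u+H_v,v)
\]
defines a map near the identity that preserves $dz\wedge dx\wedge dy$. Let $\chi(|z|)$ be a cutoff equal to 0 for $|z|\le1$ and to 1 for $|z|\ge2$. Replace $J$ on the part $|z|<3$ of a tube by its pullback under $\phi_{\chi H}$. Since $\phi_{\chi H}$ is holomorphic for $2<|z|<3$, we obtain a new complex structure on $U$. It has a holomorphic volume form if $J$ does, and it depends holomorphically on parameters in $H$.

The functions $(z,u,v)$ are coordinates on the overlap $2<|z|<3$. Up to sign, the Kodaira-Spencer class of a variation $\dot H$ is represented there by
\[
\theta(\dot H)=\frac{\dot H_v\,\partial_u-\dot H_u\,\partial_v}{1+H_{uv}}.
\]

Select some of the tubes, and list as $H_1,H_2,\dots$ all monomials $z^ku^iv^j$ ($k\in\Z$, $i,j\ge0$) on the selected tubes. Let $B=\prod\{|b_\nu|\le\epsilon_\nu\}$, with the $\epsilon_\nu>0$ small and rapidly decreasing, and give $B$ the product probability measure. Let $J^b$ be obtained by regluing with $\sum b_\nu H_\nu$.

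\begin{prop}\label{prop:generic}
Let $F\subset U$ be a smooth compact curve, possibly empty, that misses the selected tubes. For almost every $b\in B$ and every integer $n\ge1$, the rational curves of $J^{b/n}$ passing through a selected tube are $(-1,-1)$ curves, disjoint from one another and from $F$.
\end{prop}

\pf Rescaling $B$, it suffices to treat $n=1$. Consider generically injective $J^b$-holomorphic maps $f:\Sigma\to U$, with every component passing through a selected tube, of the following five kinds:
\[
\begin{array}{l|ccccc}
\Sigma&\P^1&\text{line pair}&\text{nodal cubic}&\text{cuspidal cubic}&\P^1,\ f(0)\in F\\ \hline
\chi(\mathcal T)&3&3&0&0&1\\
\dim G&3&4&1&2&2
\end{array}
\]
Here $\mathcal T=f^*T_U$ and $G=\operatorname{Aut}\Sigma$, except that in the last column we take sections tangent to $F$ at $0$ and automorphisms fixing $0$. A singular rational curve is the birational image of a nodal or cuspidal cubic. So we must show that, for almost every $b$, there are no maps of the last four kinds and $H^1(\mathcal T)=0$ for maps of the first kind.

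We claim that the classes $\theta(H_\nu)$ always span $H^1(\Sigma,\mathcal T)$. By Serre duality, a functional killing them is a meromorphic section $s$ of $f^*\Omega_U\otimes K_{\P^1}$ on the normalization of each component, with poles of total order at most 2. Evaluating $s$ on $df$ gives a quadratic differential on $\P^1$ with at most two poles, which is zero.

Choose a general radius $2<\rho<3$ in a selected tube. For every polynomial $p(u,v)$ and every $k\in\Z$,
\[
\int_{|z\circ f|=\rho}z^k\langle s,\theta(p)\rangle=0 .
\]
Hence the sum of $\langle s,\theta(p)\rangle/dz$ over the sheets vanishes at each point of the circle. Over a general point the sheets have distinct values of $(u,v)$, so we may prescribe $dp$ on them independently. It follows that $s$ kills $\partial_u$ and $\partial_v$ on each sheet. It also kills the tangent line of the sheet. Thus $s=0$, proving the claim.

Now fix $N$ and freeze $b_\nu$ for $\nu>N$. The pairs $(b,f)$ for which $\theta(H_1),\dots,\theta(H_N)$ span $H^1(\mathcal T)$ form a manifold of dimension $N+\chi(\mathcal T)$. The group $G$ acts freely on the fibers of its projection to $\C^N$. In the last four cases $\chi(\mathcal T)<\dim G$, so the image has measure zero. In the first case $H^1(\mathcal T)=0$ over regular values, and Sard's theorem applies. For each $N$, the exceptional subset of $B$ is $\sigma$-compact, so it has measure zero by Fubini's theorem. By the claim, taking the union over $N$ accounts for all $f$.\qed

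When all tubes are selected, we call these structures $J^{b/n}$ \emph{ideal}.

\subsection{Counting curves.}
An open set $V\Subset U$ is \emph{$d$-admissible} for $J$ if every non-constant genus 0 stable map of degree at most $d$ with image in $\overline V$ has image in $V$. By Gromov compactness, this condition is open in $J$, and the moduli spaces $\overline M_0(V,J,\gamma)$ are compact for $\deg\gamma\le d$. As in \cite[Lemma 2.7]{BKL}, the virtual class of \cite{LT} gives numbers $N_\gamma(V,J)$, and hence $k_\gamma(V,J)$, which are unchanged by small deformations. If $C$ is $d$-isolated, every sufficiently small neighborhood $V$ is $d$-admissible, and $k_\gamma(V,J_0)=k_\gamma(C)$.

Call a genus 0 stable map \emph{taut} if it is birational onto its image on each component, and the two branches at each node map to different local branches of the image.

\begin{lem}\label{lem:count}
Let $V$ be $d$-admissible for $J$, and let $\deg\gamma\le d$.
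\begin{enumerate}
\item For ideal $J^{b/n}$ with $n\gg0$, $k_\gamma(V,J)$ is the number of rational $J^{b/n}$-curves of class $\gamma$ in $V$. Hence $0\le k_\gamma(V',J)\le k_\gamma(V,J)$ for $d$-admissible $V'\subset V$.
\item $V$ contains finitely many rational $J$-curves of degree at most $d$.
\item $k_\gamma(V,J)$ is at least the number of taut maps of class $\gamma$ to $V$.
\end{enumerate}
\end{lem}

\pf (1) For $J^{b/n}$, each connected component of the moduli space consists of the covers of a given degree of one $(-1,-1)$ curve. Apply the multiple cover formula for such curves.

(2) Fix a polynomial in $x,y$ and a slice $z=c$ of a tube. The sum of the polynomial over the intersection of a stable map with the slice is a holomorphic function on the compact moduli space. It is therefore locally constant. So all maps in one connected component have the same image, and there are finitely many components.

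(3) By (2), all maps near a taut map $f$ land in one fixed curve. They cannot smooth a node of $f$, because the resulting annulus would have to map into a single branch of that curve. Their components and nodes are then fixed as well. So $f$ is an isolated point of the moduli space.

The relative moduli space of the family $s\mapsto J^{sb}$ has dimension at least its virtual dimension, which is 1. Near $f$ it is therefore finite and surjective over the $s$-disc. For $n\gg0$ we obtain an isolated point near $f$ in the moduli space of $J^{b/n}$. Covers of degree $e\ge2$ of $\P^1$ move in dimension $2e-2$, so this point is an embedded curve. Now use (1).\qed

Theorem \ref{thm:count} follows from Proposition \ref{prop:generic} and part (1). We record one more consequence. Suppose that a $d$-isolated smooth irreducible $C$ persists in a deformation $Y_t$. For small $t$ it remains $d$-isolated by (2), and (1) gives
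\begin{equation}\label{eq:semi}
k_j(C\subset Y)\ge k_j(C\subset Y_t)\qquad(j\le d).
\end{equation}

\section{Irreducible curves and their thickenings}\label{sec:irr}

In this section $C$ is irreducible and $d$-isolated, with $d\ge6$.

\subsection{Deforming to nodal curves.}
Let $Z'$ be a nodal curve with rational components. A \emph{chain} in $Z'$ is a map from a linear chain of $\P^1$'s which sends each component birationally to a component and is a local isomorphism at each node. Chains play the same role in \cite[Section 3]{BKL}.

\begin{lem}\label{lem:chains}
Let $g:Z\to Y$ be a finite morphism from a possibly non-reduced curve, with image $C$, which is a closed embedding over a general point of $C$. Suppose that $Z$ is the special fiber of a flat proper family whose general fiber $Z'$ is nodal with rational components. Give each component of $Z'$ the degree of its limit cycle in $Y$. Then for $j\le d$, $k_j$ is at least the number of chains of degree $j$ in $Z'$.
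\end{lem}

\pf Let $\mathcal Z$ be the family and $t$ its parameter. Choose a tube over which $g$ is an embedding. The parts of $C$ inside $|z|<4$ and outside $|z|\le1/2$ are Stein, as are their preimages in $Z$. These all have Stein neighborhoods \cite{Siu}, and a Stein manifold is a holomorphic retract of an open subset of some $\C^N$. So Cartan's Theorem B extends $g$ from the two pieces of $Z$ to maps $g_{\rm in}$ and $g_{\rm out}$ on neighborhoods in $\mathcal Z$.

After shrinking, $(g_{\rm in},t)$ is an embedding. Over $1<|z|<3$ we have $g_{\rm out}-g_{\rm in}=t\alpha$, where $\alpha$ is holomorphic with values in $\C^3$. Extend $\alpha$ through this embedding to a function of $(z,x,y,t)$, and reglue $Y$ by $\mathrm{id}+t\alpha$. We get a deformation $Y_t$ and maps $Z'\to Y_t$. These are embeddings over the middle of the tube, so they are birational onto their images. Distinct chains thus give distinct taut maps, and Lemma \ref{lem:count}(3) applies.\qed

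Suppose that $C$ is singular. Its normalization collapses a subscheme of length 2, so it factors through a nodal or cuspidal cubic $Z$. This deforms to a nodal cubic, which has chains of every degree. If $C$ has two singular points, we collapse two subschemes and obtain a curve with two nodes. That curve has at least $2\cdot3^{j-2}$ chains of degree $j\ge2$.

Suppose next that $C$ is smooth with conormal bundle $\O(-a)\oplus\O(a+2)$, $a\ge2$. The quotient $\O(-a)$ defines a double structure on $C$. Let $e=\min(a,3)$, and push this structure out along a nonzero map $\O(-a)\to\O(-e)$. The result $Z$ maps to $Y$ as in the lemma. Since $H^1(T_C(-e))=0$, it is the curve $w^2=0$ in the total space of $\O(e)$. It deforms to $w^2=t^2q^2$, with $q$ a general section of $\O(e)$: two rational curves of degree 1 meeting in $e$ points. There are chains of every degree, and at least $3\cdot2^{j-2}$ of degree $j\ge2$ when $e=3$.

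This proves Theorem \ref{thm:irr} except for smooth curves with $a\le1$.

\subsection{Thickenings of a smooth curve.}
Let $C$ be smooth. We consider Cohen-Macaulay curves $Z_j$ supported on $C$ whose ideal $I_j$ is $(y,x^j)$ in suitable coordinates at a general point. Such a curve has a unique filtration $C=Z_1\subset\dots\subset Z_j$ by curves of the same kind, and the quotients $L_i=I_i/I_{i+1}$ are line bundles on $C$ \cite{BF}.

We call $Z_j$ \emph{tight} if $L_i\cong\O(-1)$ for $1\le i<j$. Then $h^0(\O_{Z_j})=1$ and $h^1(\O_{Z_j})=0$. Put
\[
E_j=(I_j/I_1I_j)/\text{torsion},
\]
a bundle of rank 2 on $C$. For $j\ge2$, let $M_j$ be its image in $I_1/I_1^2$. There is an exact sequence
\[
0\to T_j\to E_j\to M_j\to0,
\]
where $T_j$ and $M_j$ are line bundles, generically spanned by $x^j$ and $y$.

The next lemma is a form of the criterion in \cite{Ji}. We include a proof because we assume only that rational curves do not move.

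\begin{lem}\label{lem:contract}
If $Z_\ell$ is tight, $\ell\le d$, and $E_\ell$ is globally generated, then $C$ is contractible.
\end{lem}

\pf Put $I=I_\ell$, $I_0=\O_Y$ and $L_0=\O_C$. The sheaf $I/I_1I$ is globally generated. For $0\le i<\ell$, the sheaf $I^kI_i/I^kI_{i+1}$ is a quotient of $(I/I_1I)^{\otimes k}\otimes L_i$, so it has no $H^1$. Hence $H^1(\O/I^k)=0$ for all $k$, and sections of $I/I_1I$ lift to the formal completion $\widehat Y$ along $C$. So $I$ is generated on $\widehat Y$ by global functions $t_1,\dots,t_N$.

By Grothendieck's existence theorem, $\widehat Y$ is the completion of a projective scheme $\pi:\mathbf Y\to\Spec\C[[t_1,\dots,t_N]]$ with closed fiber $Z_\ell$. We have $R^1\pi_*\O=0$, so every curve in a geometric fiber is rational.

Suppose that a fiber other than the closed one contains a curve. We then obtain a non-constant formal arc in the base and, after a ramified base change, a family of genus 0 stable maps over it. The degree is at most $\ell$, since the flat limit lies in $Z_\ell$. This is a formal arc in the space of stable maps to $Y$. As $C$ is $d$-isolated, the family lands in $C$. But the $t_i$ vanish on $C$ and not all of them vanish on the arc, a contradiction.

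Thus $\mathbf Y\to\Spec H^0(\O_{\mathbf Y})$ is an isomorphism off $C$. Let $\cL$ be ample, and let $\mathcal A$ be the image of $H^0(\cL^{-1})\otimes\cL\to\O$. The zero set of $\mathcal A$ is exactly $C$, so $\mathcal A$ is also an ideal sheaf on $Y$. Its restriction to $C$ is a quotient of a sum of copies of $\cL|_C$. So its normal linear space is weakly negative, and $C$ is contractible by Grauert's criterion \cite[\S3, Satz 8]{Gr}.\qed

\begin{lem}\label{lem:hilb}
If $Z_j$ is tight, $2\le j\le d$, and $\deg M_j\ge0$, then $k_j>0$.
\end{lem}

\pf We first show that $Z=Z_j$ is an isolated point of the Douady space. Nearby subschemes have $h^0=1$ and $h^1=0$. They are therefore Cohen-Macaulay with rational components, and so are supported on $C$. At a general point of $C$, an arc of such subschemes has ideal
\[
(y-c_1x-\dots-c_{j-1}x^{j-1},\ x^j),
\]
where the $c_i$ depend on $z$ and the parameter. If the arc is not constant, its first nonzero term is a nonzero map $I_j\to I_1/I_j$ that generically kills $x^j$. Passing to the first graded piece on which it is nonzero gives a nonzero map $M_j\to L_i=\O(-1)$. This is impossible.

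Since $h^0(\O_Z)=1$ and $h^1(\O_Z)=0$, the tangent and obstruction spaces at $Z$ are
\[
\Hom(I_j,\O_Z)=\Ext^1(\O_Z,\O_Z),\qquad\Ext^1(I_j,\O_Z)=\Ext^2(\O_Z,\O_Z).
\]
Also $K_Y|_Z$ is trivial, so these spaces are dual. As in Lemma \ref{lem:count}(3), $Z$ therefore deforms to a subscheme with $h^0=1$ and $h^1=0$ for a nearby ideal structure. This subscheme is supported on one $(-1,-1)$ curve. It is reduced, because the conormal bundle $\O(1)^{\oplus2}$ would otherwise give it nonzero nilpotent functions. So that curve has degree $j$.\qed

Lemma \ref{lem:contract} with $\ell=1$ disposes of $a\le0$, recovering a result of Reid \cite{Re}. Also $k_1>0$ always holds, by Lemma \ref{lem:count}(3).

\subsection{The case of a $(1,-3)$ curve.}
We now assume $a=1$. The quotient $\O(-1)$ of $I_1/I_1^2$ defines a tight $Z_2$ with $\deg M_2=3$.

All local coordinates $(z,x,y)$ below have $I_1=(x,y)$. A \emph{local equation} for $Z_j$ at $P\in C$ is an element $h\in I_j$ whose image generates $M_j$ at $P$. Then $I_j/(h)$ is the ideal $\mathfrak p^{(j)}$ of functions on the surface $\{h=0\}$ vanishing to order at least $j$ along $C$, and $T_j\cong\mathfrak p^{(j)}/\mathfrak p^{(j+1)}$ near $P$. Let $\nu_i(P)$ be the colength at $P$ of $L_1^{\otimes i}$ in $\mathfrak p^{(i)}/\mathfrak p^{(i+1)}$. Then
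\begin{equation}\label{eq:deg}
\deg L_i=-i+\sum_P\nu_i(P)\quad(i<j),\qquad\deg T_j=-j+\sum_P\nu_j(P).
\end{equation}

We call $P$ \emph{ordinary} if we can take $h=y$. Then $\nu_i=0$, and $T_j$ is generated by $w=x^j$. We say that $P$ has \emph{type} $(e)$, with $2\le e<j$, if we can take $h=zy-x^e$. Then $\nu_i=\lfloor i/e\rfloor$, and $T_j$ is generated by $w=x^{j-ek}y^k$ with $k=\lfloor j/e\rfloor$.

A surjection $\lambda:E_j\to\O(-1)$ that is nonzero on $T_j$ defines a tight $Z_{j+1}$, with $M_{j+1}\cong\ker\lambda$. Its local equation is
\begin{equation}\label{eq:new}
h-cw\ \text{ where $\lambda|_{T_j}$ is nonzero},\qquad uzh-w\ \text{ at a simple zero of $\lambda|_{T_j}$}.
\end{equation}
Here $w$ lifts a generator of $T_j$, $c$ and $u$ are functions of $z$, and $u$ is a unit. The first operation preserves ordinary points (change $y$) and points of type $(e)$ (change $z$). The second turns an ordinary point into one of type $(j)$.

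\begin{defn}
A tight $Z_j$ is \emph{elliptic of index} $r\in\{1,2,3\}$ if it has the following form. At one point $P$, it has a local equation whose terms have weight at least $\delta$ and which contains the indicated monomial:
\[
\begin{array}{c|cccc}
r&\text{weights of }(z,x,y)&\delta&\text{monomial}&\text{range of }j\\ \hline
1&(1,2,3)&6&z^3y&j\ge5\\
2&(1,1,2)&4&z^2y&j\ge6\\
3&(1,1,1)&3&z^2y&j\ge6
\end{array}
\]
If $r>1$, there is one point of type $(r)$. All other points are ordinary.
\end{defn}

In each case the inclusion $M_j\subset M_2=\O(3)$ vanishes to total order 3, so $M_j\cong\O$.

\begin{prop}\label{prop:cases}
One of the following holds.
\begin{enumerate}
\item There is a tight $Z_\ell$, $\ell\le6$, with $E_\ell$ globally generated.
\item There is a $Z_n$, $3\le n\le6$, with $Z_{n-1}$ tight and $L_{n-1}=\O(-2)$. Writing $L_i=L_1^{\otimes i}(\Theta_i)$, the sequence $(\Theta_2,\dots,\Theta_{n-1})$ is
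\[
(0),\quad(P,P),\quad(P,2P,2P),\quad\text{or}\quad(P,\,P+Q,\,2P+Q,\,2P+Q)\ \text{ with }P\ne Q.
\]
\item There is an elliptic $Z_j$.
\end{enumerate}
\end{prop}

\pf Start from $Z_2$. At each stage below, $\deg T_j\ge-2$ and $\deg M_j\ge0$. So either $E_j$ is globally generated, giving (1), or it has a quotient of degree $-1$ or $-2$ that is nonzero on $T_j$. A quotient of degree $-2$ gives (2), and the $\Theta_i$ are read off from the $\nu_i$. Otherwise we pass to $Z_{j+1}$. The map $\lambda|_{T_j}$ has one zero if $\deg T_j=-2$, and none if $\deg T_j=-1$.

If each zero is at an ordinary point, \eqref{eq:deg} gives
\[
\begin{array}{c|ccccc}
j&2&3&4&5&6\\ \hline
\text{types}&\text{none}&(2)&(2),(3)&(2),(3)&(2),(3),(5)\\
\deg T_j&-2&-2&-1&-2&0\\
\deg M_j&3&2&1&1&0
\end{array}
\]
and $E_6$ is globally generated. We can leave this table only at $j=3$ or $j=5$.

At $j=5$, suppose that the zero is the point of type $(2)$ or $(3)$. By \eqref{eq:new}, the new local equation is
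\[
uz(zy-x^2)-xy^2\qquad\text{or}\qquad uz(zy-x^3)-x^2y.
\]
So $Z_6$ is elliptic of index 3 or 2 respectively.

At $j=3$, suppose that the zero is the point $P$ of type $(2)$. Put $f=zy-x^2$. Then $Z_4$ has local equation $h=uzf-xy$, and $\deg M_4=1$. Use the weights $(1,2,3)$ and substitute $x=z^2\xi$, $y=z^3\eta$. On $\{h=0\}$ we find
\begin{equation}\label{eq:exp}
\eta=\xi^2+u^{-1}\xi^3+O(\xi^4),\qquad f=z^4\bigl(u^{-1}\xi^3+O(\xi^4)\bigr).
\end{equation}
Modulo $h$, a function of weight $k\le5$ has leading term $z^k$ times a combination of $1,\xi,\xi^2,\eta-\xi^2$. These vanish to orders $0,1,2,3$ in $\xi$. So a function vanishing to order 4 along $C$ has weight at least 6. Therefore $T_4$ is generated by $xf=z^6(u^{-1}\xi^4+\cdots)$. This gives $\nu_4(P)=2$ and $\deg T_4=-2$.

If the process continues and the next zero is again $P$, the new equation is $u'zh-xf$. Then $Z_5$ is elliptic of index 1. If the zero is elsewhere, it becomes a point of type $(4)$, and the equation at $P$ becomes $h-cxf$. On this surface \eqref{eq:exp} still holds, and
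\[
z(y^2-uxf)=f\,(y-cx^2).
\]
So $y^2-uxf$ begins with a unit times $z^6\xi^5$, and $\nu_5(P)\ge4$. Thus $\deg T_5\ge0$ and $\deg M_5=0$, which gives (1).\qed

In case (1), $C$ is contractible by Lemma \ref{lem:contract}. We treat the other two cases in turn.

\subsection{The case of a thickening of genus one.}

\begin{lem}\label{lem:cycle}
In case (2) of Proposition \ref{prop:cases}, $Z_n$ deforms to a cycle of rational curves of degrees
\[
(1,1,1),\quad(1,1,2),\quad(1,1,1,1,1),\quad(1,2,3)
\]
for $n=3,4,5,6$ respectively.
\end{lem}

Each of these cycles has chains of every degree. So Lemma \ref{lem:chains} gives Theorem \ref{thm:irr} in this case.

\smallskip
\pf Let $\O(1)$ be a line bundle on $Z_n$ of degree 1 on $C$, and put $A=\bigoplus_{k\ge0}H^0(\O_{Z_n}(k))$. Choose $s,t\in A_1$ lifting a basis of $H^0(\O_C(1))$, with $s(P)=0$ if $n\ge4$ and $t(Q)=0$ if $n=6$.

Since $H^1(L_i(k))=0$ for $k\ge1$, the ring $A$ is free over $\C[s,t]$ with basis $1,w_1,\dots,w_{n-1}$. Here $w_i\in I_i$ generates $L_i$. It has degree 1, except that $w_{n-1}$ has degree 2. Modulo $I_{i+j+1}$, the product $w_iw_j$ is $w_{i+j}$ times a form with divisor $\Theta_{i+j}-\Theta_i-\Theta_j$, where $\Theta_1=0$.

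For $n=3$, the curve is the triple line $w_1^3=0$ in $\P^2$.

For $n=4$, rescale so that $w_1^2=sw_2+cw_1w_2$, and absorb $cw_1$ into $s$. The curve is $w_2^2=0$ on the quadric cone $w_1^2=sw_2$.

For $n=6$, rescale so that $w_1^2-sw_2\in I_3$. An element of $A_2\cap I_k$, $k\ge3$, can be written $sv'+w_2v$ with $v'\in A_1\cap I_k$ and $v\in A_1\cap I_{k-2}$. Replacing $s,w_2$ by $s+v,w_2+v'$ moves an error of this form into $I_{2k-2}$. So we may assume $w_1^2=sw_2$. Changing $t$ and $w_3$ in the same way gives $w_1w_2=tw_3$. Then $tw_1w_3=sw_2^2$, so by freeness we may take $w_4=w_1w_3/s$ and $w_5=w_1w_4$. Thus $A$ is the $\C[s,t]$-span of
\[
1,\quad w,\quad w^2/s,\quad w^3/st,\quad w^4/s^2t,\quad w^5/s^2t
\]
in $\C(s,t)[w]/(w^6)$. This is the ring of the curve $x^6=0$ in $\P(1,2,3)$, with coordinates $(x,p,q)$: set $s=q^2$, $t=p^3$, $w=xpq$.

In these three cases, $Z_n$ is the curve $x^n=0$ in $\P(1,a,b)$, with $(a,b)=(1,1)$, $(1,2)$ or $(2,3)$. It deforms to
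\[
x(x^a-\epsilon p)(x^b-\epsilon q)=0.
\]
For $\epsilon\ne0$ the three factors are homogeneous coordinates. So this is a triangle, with sides of degrees $1,a,b$.

For $n=5$, we have $w_2w_3=w_3^2=0$, and $w_2^2$ is a nonzero multiple of $w_1w_3$. Adding a multiple of $w_1$ to $s$ and rescaling gives $w_1w_2=sw_3$. Next, $w_1^2=\alpha sw_2+t'w_3$, with $\alpha\ne0$ and $t'$ in the span of $s,t,w_1$. If $t'$ vanished at $P$, the slice $s=0$ of $Z_5$ would have embedding dimension 3. That is impossible in a 3-fold, so we may take $t=t'$. After rescaling, associativity gives the equations
\begin{equation}\label{eq:five}
w_1^2=sw_2+tw_3,\quad w_1w_2=sw_3,\quad w_2^2=w_1w_3,\quad w_2w_3=w_3^2=0.
\end{equation}

Now take the pentagon $y_ky_{k+2}=0$ ($k\in\Z/5$) in $\P^4$. Put $x_i=\sum_k\zeta^{ki}y_k$ for $0\le i\le4$, where $\zeta$ is a primitive fifth root of unity. On the pentagon,
\[
x_ix_j=\sum_k\zeta^{k(i+j)}\bigl(y_k^2+(\zeta^i+\zeta^j)y_ky_{k+1}\bigr).
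\]
The three monomials with a given value of $i+j$ modulo 5 have distinct values of $\zeta^i+\zeta^j$. So they satisfy a linear relation with all coefficients nonzero.

Give $x_i$ weight $i$, and degenerate the pentagon by taking terms of highest weight. With $(t,s,w_1,w_2,w_3)=(x_0,\dots,x_4)$, the five relations become \eqref{eq:five}, up to nonzero coefficients. The ring they define is spanned over $\C[s,t]$ by $1,w_1,w_2,w_3,w_1w_3$. Comparing with the Hilbert function of the pentagon shows that it is free on these elements and is the ring of the flat limit. The same rescaling identifies this limit with $Z_5$.\qed

\subsection{The case of an elliptic thickening.}
Fix an index $r$ and its weights. Let $h\in I_1$ have leading form $h_0$ of weight $\delta$, containing the indicated monomial.

\begin{lem}\label{lem:cone}
Suppose that $h_0$ is very general. Then a function on $\{h=0\}$ vanishing to order $i\ge1$ along $C$ has weight at least $\lfloor i/r\rfloor+1$. Moreover
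\[
\nu_i(P)=i-1\quad(r=1),\qquad\nu_i(P)=i-1-\lfloor i/r\rfloor\quad(r=2,3).
\]
\end{lem}

\pf The ring $\C[z,x,y]/(h_0)$ is the section ring of a line bundle $\O(1)$ of degree $r$ on a smooth elliptic curve $\Gamma$. The axis $C$ corresponds to a point $e\in\Gamma$. Every general triple $(\Gamma,\O(1),e)$ arises in this way. So for very general $h_0$, the bundle $\O(1)(-re)$ is not torsion.

Let $a,b$ be the weights of $x,y$, and substitute $x=z^a\xi$, $y=z^b\eta$. The indicated monomial lets us solve for $\eta$. The strict transform of the surface then has coordinates $(z,\xi)$ near $e$, with $\Gamma=\{z=0\}$ and $C=\{\xi=0\}$. A function of weight $k$ on the surface pulls back to $z^k(\sigma+O(z))$, where $0\ne\sigma\in H^0(\Gamma,\O(k))$. If it vanishes to order $i$ along $C$, then $\sigma$ vanishes to order $i$ at $e$. This forces $rk\ge i$, and equality is excluded because $\O(1)(-re)$ is not torsion.

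Conversely, let $k=\lfloor i/r\rfloor+1$. Some section of $\O(k)$ vanishes to order exactly $i$ at $e$. When $rk=i+1$, this again uses the non-torsion condition. For $k'>k$, sections of $\O(k')$ surject onto $\O_\Gamma/\mathfrak m_e^i$. So we can add terms of increasing weight to remove all monomials $z^{k'}\xi^l$ with $l<i$. This gives a formal function vanishing to order $i$ along $C$, whose coefficient of $\xi^i$ is a unit times $z^k$. Colengths can be computed after completion, and $L_1$ is generated by $z^a\xi$. Hence $\nu_i(P)=ai-k$.\qed

\begin{lem}\label{lem:step}
If $Y$ contains an elliptic $Z_j$, then there is a deformation $Y_t\supset C$ which, for all but countably many small $t$, contains an elliptic $Z_{j+1}$.
\end{lem}

\pf Let $h$ be the local equation at $P$. Put $h_t=h+tg$, where $g\in I_1$ is a very general form of weight $\delta$. Near a small annulus around $P$ in $C$, both $(z,x,h)$ and $(z,x,h_t)$ are coordinates. Reglue $Y$ by identifying them. The resulting $Y_t$ contains $C$. It also contains a thickening $Z_j$ which is unchanged away from $P$ and lies on $\{h_t=0\}$ near $P$.

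For small $t$ we still have $\deg L_1=-1$. For all but countably many $t$, Lemma \ref{lem:cone} applies to $h_t$. Including the point of type $(r)$, it gives $\sum\nu_i=i-1$. So $Z_j$ is tight by \eqref{eq:deg}.

In the allowed range of $j$ we have $\lfloor j/r\rfloor+1\ge\delta$. So every element of $I_j$ has weight at least $\delta$ at $P$. Its image in $I_1/I_1^2$ is then divisible by the power of $z$ in the indicated monomial. It follows that $h_t$ generates $M_j$. Thus $M_j\cong\O$, and $\deg T_j=-1$ by \eqref{eq:deg}.

Therefore $E_j=T_j\oplus M_j$, and projection to $T_j$ defines a tight $Z_{j+1}$. Its local equation at $P$ is $h_t-cw$ with $w\in I_j\cap I_1^2$. This has weight $\delta$ and still contains the indicated monomial. The other points keep their types.\qed

We can now finish the proof of Theorem \ref{thm:irr}. In case (3), finitely many applications of Lemma \ref{lem:step} give a 3-fold in which $C$ is $d$-isolated and has an elliptic $Z_j$ with $j\ge d$. For $2\le i\le d$, the subcurve $Z_i$ is tight and $M_i\supset M_j\cong\O$. So $k_i>0$ in that 3-fold by Lemma \ref{lem:hilb}, and in $Y$ by \eqref{eq:semi}.\qed

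\smallskip
\textsc{Proof of Corollary \ref{cor:global}:} Let $C$ be the union of the rational curves of degree at most $\deg\beta$. Then $n_\beta$ is the sum of $k_\gamma(C)$ over the cycles $\gamma$ of class $\beta$. All terms are non-negative, and each rational curve contributes at least 1 by Lemma \ref{lem:count}(3). This proves (1), and Theorem \ref{thm:irr} gives (3).

Suppose that equality holds for all $\beta$. Then $k_\gamma=1$ for single curves and $k_\gamma=0$ for all other cycles. Two curves that meet would give a taut map with two components, and a singular curve would have $k_2>0$. So the curves are smooth and disjoint. For a smooth curve, $k_1$ is the length of its Hilbert scheme, which is 1 only for a $(-1,-1)$ curve. The converse is the multiple cover formula.\qed

\section{Relating reducible curves to irreducible ones}\label{sec:red}

Let $C$ be connected and isolated, with $m\ge2$ components, and suppose that $C_1$ is contractible. After shrinking $U$, the flop $U^+$ of $C_1$ exists and is smooth \cite{Re}, \cite[Theorem 2.4]{Ko}. It replaces $C_1$ by a smooth rational curve $C_1^+$. Let $C^+$ be the union of $C_1^+$ with the transforms of the other components.

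The transform of a line bundle that is positive on $C_1$ is negative on $C_1^+$. By the negativity lemma \cite[Lemma 3.39]{KM}, every irreducible compact curve $R\ne C_1$ satisfies
\begin{equation}\label{eq:neg}
D_i\cdot R\le D_i^+\cdot R^+,
\end{equation}
with equality if $R$ misses $C_1$. Define $\iota:H_2(C^+,\Z)\to H_2(C,\Z)$ by $\iota\gamma=\sum(D_i^+\cdot\gamma)[C_i]$. It preserves the coefficients with $i\ge2$, and it is injective because $D_1^+\cdot C_1^+<0$.

\begin{lem}\label{lem:flop}
The curve $C^+$ is isolated. If $\gamma$ is not a multiple of $[C_1^+]$, then $k_\gamma(C^+)\le k_{\iota\gamma}(C)$, where $k$ is zero on non-effective classes.
\end{lem}

\pf By \eqref{eq:neg}, rational curves of bounded degree near $C^+$ transform to rational curves of bounded degree near $C$. So $C^+$ is isolated.

Take corresponding neighborhoods $V$ and $V^+$, admissible for the degrees in question. Apply Proposition \ref{prop:generic} to $U^+$, selecting the tubes with $i\ge2$ and taking $F=C_1^+$. A curve that misses these tubes is holomorphic for the original structure. So, in the degrees in question, the rational curves in the reglued $V^+$ are $C_1^+$ and some $(-1,-1)$ curves, all disjoint. Exactly $k_\gamma(C^+)$ of them have class $\gamma$.

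The same regluing can be made in $U$. These curves miss $C_1^+$, so they also lie in the reglued $V$, where they have class $\iota\gamma$. Apply Lemma \ref{lem:count}(3).\qed

\smallskip
\textsc{Proof of Theorem \ref{thm:red}:} If $C$ is contractible, the classes with $k_\gamma\ne0$ are restrictions of positive roots of an ADE root system, so there are finitely many \cite[Section 2]{BKL}, \cite{NW}.

For the converse we may assume $m\ge2$, by Theorem \ref{thm:irr}. Let $\cL=\O(\sum D_i)$, and use the same letter for its transforms under flops. We maintain three properties:
\begin{enumerate}
\item the curve is isolated;
\item $\cL\cdot\gamma\ne0$ whenever $k_\gamma\ne0$;
\item the non-negative integer $\mu=\sum_{\cL\cdot\gamma>0}k_\gamma$ is finite.
\end{enumerate}
They hold at the start. Suppose that some component has positive $\cL$-degree. It is isolated, and by (3) only finitely many of its $k_j$ are nonzero. By Theorem \ref{thm:irr} it is contractible, so we may flop it.

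We have $\cL\cdot\iota\gamma=\cL\cdot\gamma$, and the new curve has negative $\cL$-degree. So Lemma \ref{lem:flop} preserves the three properties. It also shows that $\mu$ drops by at least the number $k_1\ge1$ of the flopped component. After finitely many flops we reach $C'\subset U'$ with $U'\setminus C'\cong U\setminus C$, on which the transform $\cL'$ is negative on every component.

Choose a metric of positive curvature on $\cL$ and a metric of negative curvature on $\cL'$. Let $\tau:\cL\to\cL'$ be their identification over $U\setminus C$. Then $\psi=\log|\tau|^2$ is strictly plurisubharmonic on $U\setminus C$. It is bounded above near $C$, since $C$ has codimension 2.

Let $W$ be the normalized graph of $U\dashrightarrow U'$, with projections $p$ and $q$. The meromorphic section $\tau$ of $p^*\cL^{-1}\otimes q^*\cL'$ is bounded, and hence holomorphic. This bundle is negative on every curve in $p^{-1}(C)$, and such curves cover $p^{-1}(C)$. So $\tau$ vanishes there, and $\psi\to-\infty$ along $C$.

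For $c\ll0$, the set $C\cup\{\psi<c\}$ is therefore a strongly pseudoconvex neighborhood of $C$. By the maximum principle, $C$ is its maximal compact analytic subset of positive dimension. Its Remmert reduction contracts $C$ \cite[\S2]{Gr}.\qed

\section{Explicit computation for a $(2,-4)$ curve}\label{sec:ex}

We finish with a smooth curve for which the $k_j$ are positive and bounded. It shows that the condition $a\ge3$ in Theorem \ref{thm:irr} cannot be weakened.

Take an elliptic K3 surface with a fiber $F=2\tilde C+G_1+\dots+G_4$ of type $I_0^*$. Contract the $G_i$ to nodes, obtaining a surface $S$ and a smooth curve $C\subset S$. Let $f$ and $g_i$ be the periods of $F$ and $G_i$. The functions $f,g_1^2,\dots,g_4^2$ are part of a coordinate system on the deformation space of $S$, and $g_i^2$ smooths the $i$-th node.

Let $Y$ be the total space over an arc with $f=t$ and $g_i^2=c_it$, for general constants $c_i$. It is smooth with trivial canonical bundle. The fiber $2C\subset S$ has genus one, so the conormal bundle of $C$ has a quotient $\O(-2)$. Hence $C$ is a $(2,-4)$ curve.

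A rational curve of degree $j$ near $C$, other than $C$, lies in a fiber with $t\ne0$. Its class is $\frac j2F+\sum m_iG_i$ with $m_i\in\frac j2+\Z$. Its square $-2\sum m_i^2$ is at least $-2$, and its period vanishes. So the fiber lies over the zero set of
\[
\prod_{\pm}(jf\pm g_1\pm g_2\pm g_3\pm g_4)\quad(j\text{ odd}),\qquad
f\prod_{i=1}^4(j^2f^2-4g_i^2)\quad(j\text{ even}).
\]
Along the arc these vanish to orders $8$ and $1+4$. In particular $C$ is isolated.

Now perturb the arc so that it meets these divisors transversely, at surfaces of Picard number one. Each intersection with $f\ne0$ gives one smooth rational curve, which is a $(-1,-1)$ curve by transversality. It lies near $C$, because its limit is a connected divisor in the fibers of the elliptic fibration and its class is not a multiple of $F$. This accounts for 8 curves when $j$ is odd, and 4 when $j$ is even.

Over $f=0$ we get a general elliptic surface. It has six nodal fibers near $C$, since $I_0^*$ has Euler number 6. Each has degree 2. The finite subchains of its universal cover are configurations of type $A$ in a smooth surface, whose periods are multiples of $f$ and so vanish transversely. By \cite[Propositions 2.10 and 3.2]{BKL}, each nodal fiber contributes 1 to $k_j$ for every even $j$.

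Thus $k_j=8$ for odd $j$ and $k_j=10$ for even $j$. The covers of $C$ of degree $d$ contribute
\[
N_d=\sum_{n|d}\frac{9+(-1)^{d/n}}{n^3}.
\]

\end{document}
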